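\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{definition}[propo]{Definition}
\newtheorem{corollary}[propo]{Corollary}
\newtheorem{thm}[propo]{Theorem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{{\rm d}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\cx}{\mathsf{x}}
\newcommand{\cy}{\mathsf{y}}
\newcommand{\cv}{\mathsf{v}}
\newcommand{\cw}{\mathsf{w}}
\newcommand{\cz}{\mathsf{z}}
\newcommand{\vs}{\circledast}
\newcommand{\cs}{\boxplus}
\newcommand{\lb}{\bar{\ell}}

\begin{document}

\title{Irregular Parity-Check Codes, Belief Propagation,\\ and Shannon Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

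\begin{abstract}
This paper proves that irregular low-density parity-check (LDPC) codes, drawn from the standard unstructured ensemble, achieve the capacity of every binary-input symmetric memoryless channel under belief propagation. To our knowledge, this was previously known only for the erasure channel. The degree distributions are explicit and universal: for a given rate and gap, one pair works for all channels whose capacity exceeds the rate by that gap. It is also shown that the check degrees must be widely spread. If their standard deviation is at most a constant times their mean, as in the usual designs, then capacity can be approached only on erasure channels. The construction extends to all finite fields, hence to arbitrary discrete memoryless channels, and yields fountain codes which are universal over all symmetric channels.
\end{abstract}
\thispagestyle{empty}

\newpage
\pagenumbering{arabic}

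\section{Introduction}
This paper is concerned with the rates at which codes on sparse random graphs can be decoded by belief propagation (BP). We ask whether a choice of degrees alone, with the edges placed at random, can bring these rates to the Shannon limit. We first recall where the question comes from.

A sparse graph code used on a noisy channel is an example of a graphical channel, in which a hidden vector is observed through many local noisy measurements. Abbe and Montanari \cite{AM} showed that, under a convexity hypothesis, the normalized conditional entropy of the hidden vector converges. For low-density generator-matrix (LDGM) codes of even degree, this established a threshold conjectured in \cite{KPSS}. The limit for LDGM codes was later computed in \cite{CKPZ,BJ}, following the bounds of \cite{Mon}. These results describe what an optimal decoder can learn. The interest of sparse codes lies however in iterative decoding, and BP typically stops short of the optimal decoder.

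For the regular LDPC codes of Gallager \cite{Gal}, increasing the degrees brings the optimal decoder to capacity but eventually makes BP worse. Luby, Mitzenmacher, Shokrollahi and Spielman \cite{LMSS} discovered that irregular degrees close the gap on the binary erasure channel, and Shokrollahi \cite{Sho} showed that the checks may even be kept regular. Richardson, Shokrollahi and Urbanke \cite{RU01,RSU} extended the analysis to all binary-input symmetric channels by means of density evolution, and found numerically ensembles very close to capacity. On the Gaussian channel a gap of $0.0045$ dB was reached \cite{CFRU}. Whether the gap can be made to vanish became a basic open problem of the theory \cite{RU08}. We are not aware of a solution for any channel other than the erasure channel. The difficulty is that a capacity-approaching ensemble must nearly have a continuum of density evolution fixed points \cite{MMRU}. For erasures this amounts to matching two power series, whereas in general the fixed points are probability measures with no usable closed form.

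Capacity has since been reached with efficient decoders by other constructions, notably polar codes \cite{Ari} and spatially coupled LDPC codes \cite{KRU,KYMP}. The latter impose a one-dimensional geometry on the graph, and are universal over channels of a given capacity. The classical irregular sequences for the erasure channel are not universal \cite{LU}.

This paper shows that the original ensembles achieve capacity, and do so universally. We take both degree distributions to be essentially \emph{uniform from the edge perspective}, so that the fraction of nodes of degree $j$ is proportional to $1/j$ over a long range. The information exchanged across an edge can be computed from either of its two ends. With this choice both computations telescope, and the channel enters the resulting inequality only through its entropy. No description of the message distributions is needed, and the proof is short.

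We also prove a converse, which explains why the usual designs could not settle the question. On any binary-input symmetric channel other than an erasure channel, ensembles with regular, concentrated or Poisson check degrees stay bounded away from capacity, whatever the variable degrees are. This covers the type of ensemble optimized in \cite{RSU,CFRU}.

Finally we return to LDGM codes, in their rateless form \cite{Lub,Rap}. Etesami and Shokrollahi \cite{ES} showed that Raptor codes, which select information symbols uniformly, cannot be universal over symmetric channels. We show that selecting the symbols with suitable weights gives universality. Weighted selection was used for unequal error protection in \cite{RVF}, and an approach to universality through spatial coupling was proposed in \cite{AU}.

One way to picture the construction is that the logarithm of the degree plays the part of the position in a spatially coupled chain, with decoding advancing from high variable degrees to low ones. The exponential power allocation of sparse superposition codes \cite{JB} is similar in spirit. The tools used below, namely the entropy duality rule, the stability condition and the potential function, are standard \cite{RU08,Mon,KYMP}. Our degrees are very large as a function of the gap to capacity, and we make no claim of practicality.

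\section{The model}\label{model-sec}
Let $q$ be a prime power and $\F=\F_q$. Entropies and rates are in base $q$. The reader may keep $q=2$ in mind.

\begin{itemize}
\item A channel $\cv$ has input alphabet $\F$ and an arbitrary output. Let $P$ be the posterior distribution of a uniform input given the output. We identify channels for which $P$ has the same law. The channel is {\bf symmetric} if this law is invariant under all permutations $z\mapsto gz+g'$ of $\F$, $g\neq0$. For $q=2$ these are the usual binary-input output-symmetric channels. All channels are symmetric unless stated otherwise.

\item The entropy, error probability and Bhattacharyya parameter of $\cv$ are
\begin{align*}
H(\cv)=-\E\sum_z P(z)\log_q P(z),\quad \Err(\cv)=1-\E\max_zP(z),\quad B(\cv)=q\,\E\sqrt{P(z)P(z')},
\end{align*}
where the last quantity is the same for all $z\ne z'$. The capacity is $I(\cv)=1-H(\cv)$. We write $\Delta_0$ for the useless channel, $\Delta_\infty$ for the perfect one, and $\cv'\succeq\cv$ if $\cv$ is a degradation of $\cv'$. A convex combination of channels is the channel which picks one of them at random and reveals the choice. The three functionals are linear in such combinations.

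\item The channel $\cv\vs\cw$ sends its input through $\cv$ and $\cw$ independently. The channel $\cv\cs\cw$ writes its input as $U_1+U_2$, with $U_1$ uniform and independent of the input, and sends $U_1$ through $\cv$ and $U_2$ through $\cw$. Both operations are commutative, associative, bilinear and monotone for $\succeq$, and they preserve symmetry. Their units are $\Delta_0$ and $\Delta_\infty$ respectively, and $B(\cv\vs\cw)=B(\cv)B(\cw)$.
\end{itemize}

A {\bf degree distribution pair} consists of two polynomials $\lambda(z)=\sum_\ell\lambda_\ell z^{\ell-1}$ and $\rho(z)=\sum_k\rho_kz^{k-1}$. Here $\lambda_\ell$ is the fraction of edges attached to variables of degree $\ell$, and $\rho_k$ the fraction attached to checks of degree $k$. The average variable degree, the fraction of variables of degree $\ell$, and the design rate are
\begin{align}
\lb=\frac1{\int_0^1\lambda},\qquad L_\ell=\frac{\lb\lambda_\ell}{\ell},\qquad r(\lambda,\rho)=1-\frac{\int_0^1\rho}{\int_0^1\lambda}.
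\end{align}
The ensemble ${\rm LDPC}(n,\lambda,\rho)$ has $n$ variables and is obtained by matching the variable and check half-edges uniformly at random. We let $n$ run over the integers for which the node counts are integral. A codeword is a vector of $\F^n$ whose sum over the edges of each check vanishes. The rate of the code is at least the design rate.

{\bf Density evolution} on a channel $\cc$ is the recursion
\begin{align}
\cx_0=\cc,\qquad \cy_t=\sum_k\rho_k\,\cx_t^{\cs(k-1)},\qquad \cx_{t+1}=\cc\vs\sum_\ell\lambda_\ell\,\cy_t^{\vs(\ell-1)}.\label{de}
\end{align}
Since $\cx_1\succeq\cx_0$, both sequences increase for $\succeq$. On a tree-like neighborhood, BP computes the posterior of the root in the tree code. With ties broken at random, its error probability does not depend on the codeword. The symbol error probability after $t+1$ rounds therefore converges, as $n\to\infty$, to
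\begin{align}
\sum_\ell L_\ell\,\Err(\cc\vs\cy_t^{\vs\ell}),\label{ber}
\end{align}
see \cite{RU01}, and \cite{BB} for non-binary alphabets. We say that $(\lambda,\rho)$ {\bf decodes} $\cc$ if $H(\cy_t)\to0$. By Lemma \ref{ineq} below, this is equivalent to \eqref{ber} tending to zero.

\section{Main Results}\label{main-sec}
We begin with the degree distributions.

\begin{definition}
For integers $a,b,K\geq0$ and $M,N\geq1$, the flat pair is
\begin{align}
\lambda(z)=\frac1N\sum_{j=a}^{a+N-1}z^j,\qquad \rho(z)=\frac1{M+K}\Big(Kz^b+\sum_{j=b}^{b+M-1}z^j\Big).\label{flat}
\end{align}
\end{definition}

The simplest case is $b=K=0$. These two parameters serve only to avoid checks of small degree.

\begin{thm}\label{main}
Let $0<r<r+\delta<1$ and $b\geq0$. There exist a flat pair, with design rate larger than $r$ and all degrees larger than $b$, and a constant $C$, such that for every symmetric channel $\cc$ with $I(\cc)\geq r+\delta$,
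\begin{align}
H(\cy_t)\leq C/t\qquad\text{for all }t\geq1.
\end{align}
In particular, this pair decodes all symmetric channels of capacity at least $r+\delta$.
\end{thm}

The proof is in Section \ref{proof-sec}.

The next result concerns the spread of the check degrees. If $k$ is the degree of a uniformly chosen check, then $\rho'(1)\int_0^1\rho=\E[k(k-1)]/(\E k)^2$. This ratio is bounded for regular, concentrated and Poisson check degrees. For flat pairs it grows like $\frac12\ln M$. We count $\Delta_0$ and $\Delta_\infty$ among the erasure channels.

\begin{thm}\label{converse}
Let $q=2$, let $\cc$ be a symmetric channel which is not an erasure channel, and let $\kappa<\infty$. There exists $\delta=\delta(\cc,\kappa)>0$ such that every pair which has all degrees at least $2$, satisfies $\rho'(1)\int_0^1\rho\leq\kappa$, and decodes $\cc$, has
\begin{align}
r(\lambda,\rho)\leq I(\cc)-\delta.
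\end{align}
\end{thm}

The proof is in Appendix \ref{converse-app}. Together with \cite{Sho}, the theorem shows that check-regular ensembles achieve the capacity of a binary-input symmetric channel under BP if and only if it is an erasure channel.

We now turn to rateless LDGM codes.

\begin{definition}
The flat fountain code with parameters $M,N\geq2$ encodes $X\in\F^n$ into a stream of independently generated symbols. For each symbol, draw $k\in\{1,\dots,M\}$ with probability proportional to $1/k$. Then draw $k$ independent indices, choosing $i\in[n]$ with probability proportional to $N^{i/n}$, and output the sum of the corresponding $X_i$. The indices are known to the receiver.
\end{definition}

\begin{thm}\label{fountain}
For all $\delta,\eps\in(0,1)$ there exist $M,N$ with the following property. Let $\cc$ be any symmetric channel and let $\alpha I(\cc)\geq1+\delta$. If $\lceil\alpha n\rceil$ symbols of the flat fountain code are received through $\cc$, then $\lceil 3M\alpha/\delta\rceil+1$ rounds of BP leave an expected fraction at most $\eps+o(1)$ of the $X_i$ in error, as $n\to\infty$.
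\end{thm}

Note that the encoder depends neither on the channel nor on its capacity. The proof is in Appendix \ref{fountain-app}.

\section{Applications}\label{app-sec}
We give three consequences, whose proofs are collected in Appendix \ref{cor-app}.

\subsection{Block error probability}
Density evolution controls the fraction of wrong symbols. Since Theorem \ref{main} allows a large minimum degree, the remaining errors can be removed by the expansion argument of \cite{SS,LMSS2}. By the flipping algorithm we mean the procedure which changes one symbol at a time, for as long as some such change reduces the number of violated checks.

\begin{corollary}\label{block}
Let $0<r<r+\delta<1$. There exist a pair $(\lambda,\rho)$ and constants $T,\xi>0$ such that, with probability $1-o(1)$, a code drawn from ${\rm LDPC}(n,\lambda,\rho)$ has the following properties. Its rate is at least $r$ and its minimum distance is at least $\xi n$. For every symmetric channel of capacity at least $r+\delta$ and every codeword, $T$ rounds of BP followed by the flipping algorithm return that codeword with probability at least $1-e^{-\xi n}$. The decoder uses $O(n)$ arithmetic operations.
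\end{corollary}

\subsection{Arbitrary discrete memoryless channels}
Symmetry can be dispensed with by mapping a large field onto the input alphabet and applying an affine map in each coordinate, as in \cite{BB,STA}.

\begin{corollary}\label{dmc}
Let $W$ be any discrete memoryless channel and let $R$ be a positive rate below its capacity, in bits. There exist a field $\F_q$, a map $f$ from $\F_q$ to the inputs of $W$, LDPC codes with a fixed flat pair and rate at least $R$ bits, and coefficients $g_i\neq0$, $g_i'$, such that the following holds. If a uniform codeword $X$ is sent as $(f(g_iX_i+g_i'))_{i\leq n}$, then the decoder of Corollary \ref{block} fails with probability $e^{-\Omega(n)}$.
\end{corollary}

\subsection{Conditional entropy of encoded channels}
A fountain code followed by a channel is a graphical channel with parity kernels, of the kind studied in \cite{AM} but with mixed arities and weighted vertices. Let $X$ be uniform, let $G$ be the hypergraph of the first $\lceil\alpha n\rceil$ symbols, and let $Y$ be the channel outputs. For any code, the conditional entropy $H_G(X|Y)$ is at least $n(1-\alpha I(\cc))_+-1$. One ensemble nearly meets this bound for all channels and densities.

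\begin{corollary}\label{entropy}
For every $\delta\in(0,1)$ there is a flat fountain code such that, for every symmetric channel $\cc$ and every $\alpha>0$, almost surely
\begin{align}
\limsup_{n\to\infty}\Big|\frac1nH_G(X|Y)-\big(1-\alpha I(\cc)\big)_+\Big|\leq2\delta.
\end{align}
\end{corollary}

\section{Proof of Theorem \ref{main}: Entropy balance across an edge}\label{proof-sec}
We use three lemmas, proved in Appendix \ref{lemma-app}. The first is the duality rule for entropy.

\begin{lemma}\label{duality}
For symmetric channels $\cx,\cy$,
\begin{align}
J(\cx,\cy)\equiv H(\cx)-H(\cx\vs\cy)=H(\cx\cs\cy)-H(\cy).\label{J}
\end{align}
Moreover $0\leq J(\cx,\cy)\leq H(\cx)$, and if $\cx'\succeq\cx$, then
\begin{align}
J(\cx,\cy)\leq J(\cx',\cy)+H(\cx)-H(\cx').\label{Jstep}
\end{align}
\end{lemma}

In particular the sequence $h_j=H(\cx^{\cs j})$ is nondecreasing, and $h_j\leq jH(\cx)$.

\begin{lemma}\label{ineq}
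Every symmetric channel satisfies
\begin{align*}
\Err\leq qH,\qquad H\leq qB,\qquad B^2\leq q^2\Err,\qquad I\leq2q(1-B).
\end{align*}
Consequently, for $a\geq2$,
\begin{align}
H(\cy^{\vs a})\leq q^4e^{-(a-2)I(\cy)/(2q)}\,H(\cy).\label{power}
\end{align}
\end{lemma}

The third lemma is needed only when $b>0$. It says that a bounded excess of checks of the smallest degree is enough to start the decoder.

\begin{lemma}\label{seed}
For $b\geq0$ and $r,\eta>0$ there is an integer $K$ such that, for every symmetric $\cx$ with $I(\cx)\geq r$, the numbers $h_j=H(\cx^{\cs j})$ satisfy $h_b-K(h_{b+1}-h_b)\leq\eta$. For $b=0$ one can take $K=0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a rational $\gamma$ with $\gamma(1-r-\delta)<1<\gamma(1-r)$, and define $\eta>0$ by
\begin{align*}
\gamma(1-r-\delta)=1-3\eta.
\end{align*}
Take $K$ from Lemma \ref{seed}, and take $a\geq\max(b,2)$ so large that
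\begin{align}
(\gamma+b)\,q^4e^{-(a-2)\eta/(2q)}\leq\tfrac12.\label{choice}
\end{align}
Let $M+K=\gamma N$. As $N\to\infty$ along integers for which $\gamma N$ is integral,
\begin{align}
1-r(\lambda,\rho)=\frac1\gamma\cdot\frac{\frac K{b+1}+\sum_{j=b+1}^{b+M}\frac1j}{\sum_{j=a+1}^{a+N}\frac1j}\longrightarrow\frac1\gamma<1-r.\label{rate}
\end{align}
Fix $N$ for which the design rate exceeds $r$. None of these choices involves the channel.

Now let $I(\cc)\geq r+\delta$. Fix $t$, and put $h_j=H(\cx_t^{\cs j})$ and $d_t=H(\cx_t)-H(\cx_{t+1})\geq0$. Insert \eqref{flat} in \eqref{de}. The first expression for $J$ in \eqref{J} telescopes on the variable side, and the second telescopes on the check side:
\begin{align}
J(\cx_{t+1},\cy_t)&=\frac{H(\cc\vs\cy_t^{\vs a})-H(\cc\vs\cy_t^{\vs(a+N)})}{N},\\
J(\cx_t,\cy_t)&=\frac{K(h_{b+1}-h_b)+h_{b+M}-h_b}{M+K}.
\end{align}
We have $H(\cy_t)\leq h_{b+M}$, because $H(\cy_t)$ is an average of $h_j$ with $j<b+M$. Hence \eqref{Jstep} gives
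\begin{align}
H(\cy_t)\leq\gamma\,H(\cc\vs\cy_t^{\vs a})+\big[h_b-K(h_{b+1}-h_b)\big]+(M+K)\,d_t.\label{key}
\end{align}

We apply \eqref{key} twice, at a time $t$ for which $(M+K)d_t\leq\eta$. First, use $H(\cc\vs\cy_t^{\vs a})\leq H(\cc)\leq1-r-\delta$ and Lemma \ref{seed}, which applies since $\cx_t\succeq\cc$. This yields
\begin{align*}
H(\cy_t)\leq(1-3\eta)+\eta+\eta,\qquad\text{that is,}\qquad I(\cy_t)\geq\eta.
\end{align*}
Second, use $H(\cc\vs\cy_t^{\vs a})\leq H(\cy_t^{\vs a})$, and bound the bracket by
\begin{align*}
h_b\leq bH(\cx_t)=bH(\cx_{t+1})+bd_t\leq bH(\cy_t^{\vs a})+bd_t.
\end{align*}
By \eqref{power}, \eqref{choice} and $I(\cy_t)\geq\eta$, we obtain
\begin{align*}
H(\cy_t)\leq(\gamma+b)H(\cy_t^{\vs a})+(M+K+b)d_t\leq\tfrac12H(\cy_t)+(M+K+b)d_t.
\end{align*}
Thus $H(\cy_t)\leq2(M+K+b)d_t$. At the other times, $H(\cy_t)\leq1\leq(M+K)d_t/\eta$. Since $\eta\leq1/3$, in both cases $H(\cy_t)\leq Cd_t$ with $C=(M+K+b)/\eta$. Finally $\sum_td_t\leq1$ and $H(\cy_t)$ is nonincreasing, so $tH(\cy_t)\leq C$.
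\end{proof}

On the binary erasure channel the result can be checked by hand. Take $b=K=0$ and $a\geq1$, and let $\eps,x_t,y_t$ be the erasure probabilities of $\cc,\cx_t,\cy_t$. Summing the two geometric series gives
\begin{align*}
x_{t+1}=\frac{\eps M}{N}\,x_t\cdot\frac{y_t^a(1-y_t^N)}{1-(1-x_t)^M}\leq\frac{\eps M}N\,x_t,
\end{align*}
because $y_t\leq1-(1-x_t)^M$. The threshold is at least $N/M$, while the design rate tends to $1-N/M$. For $a\geq2$ there are no variables of degree two. Unlike the sequences of \cite{LMSS,Sho}, flat pairs are therefore far from equality in the stability condition $\lambda_2\rho'(1)B(\cc)\leq1$, which would tie the design to a particular channel.

For $b=0$ and fixed $q,r$, the proof allows $a=O(1/\delta)$, and \eqref{rate} then gives $\ln N=O(\delta^{-1}\ln\delta^{-1})$. The known lower bound on the average degree is of order $\ln\delta^{-1}$ \cite{SU}. We do not know whether degrees polynomial in $1/\delta$ suffice beyond the erasure channel.

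\newpage
\appendix

\section{Proofs of Lemmas \ref{duality}, \ref{ineq} and \ref{seed}}\label{lemma-app}

\begin{proof}[Proof of Lemma \ref{duality}]
Let $U_1,U_2$ be independent and uniform, and let $Y_1,Y_2$ be their outputs through $\cx,\cy$. The chain rule gives
\begin{align*}
H(\cx)+H(\cy)=H(U_1+U_2|Y_1,Y_2)+H(U_1|Y_1,Y_2,U_1+U_2).
\end{align*}
The first term is $H(\cx\cs\cy)$. Given $U_1+U_2=z$, the symbol $U_1$ is uniform and $Y_2$ is the output of $z-U_1$ through $\cy$. By symmetry of $\cy$, the second term is $H(\cx\vs\cy)$. This proves \eqref{J}. The bounds on $J$ follow from its first expression, and \eqref{Jstep} is the inequality $H(\cx'\vs\cy)\leq H(\cx\vs\cy)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ineq}]
Shannon entropy is at least the min-entropy, and $1-\max P\leq-\ln\max P$. Hence $\Err\leq H\ln q\leq qH$. Shannon entropy is at most the R\'enyi entropy of order $1/2$, so by Jensen's inequality
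\begin{align*}
H\leq\log_q\E\Big(\sum_z\sqrt{P(z)}\Big)^2=\log_q\big(1+(q-1)B\big)\leq qB,
\end{align*}
where we used $q-1\leq q\ln q$. For $z\neq z'$ we have $P(z)P(z')\leq1-\max P$, whence $B\leq q\sqrt\Err$. Bounding relative entropy by the $\chi^2$ divergence, and summing over unordered pairs,
\begin{align*}
I\ln q\leq\E\sum_{\{z,z'\}}\big(P(z)-P(z')\big)^2\leq2\,\E\sum_{\{z,z'\}}\big(\sqrt{P(z)}-\sqrt{P(z')}\big)^2=2(q-1)(1-B).
\end{align*}
This gives $I\leq2q(1-B)$. Finally $H(\cy^{\vs a})\leq qB(\cy)^2B(\cy)^{a-2}$, with $B^2\leq q^3H$ and $B\leq e^{-I/(2q)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{seed}]
If $b=0$ then $h_b=0$, so let $b\geq1$. Symmetric channels, viewed as laws on the simplex, form a weakly compact set. The posterior of $\cx^{\cs j}$ is the convolution of $j$ independent posteriors of $\cx$, so $h_j$ is continuous in $\cx$. It is therefore enough to show that $h_{b+1}>h_b$ on the compact set where $I(\cx)\geq r$ and $h_b\geq\eta$. Any $K$ larger than the inverse of the minimum of $h_{b+1}-h_b$ on this set will then do.

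Let $\cw=\cx^{\cs b}$ and suppose that $h_{b+1}=h_b$. By \eqref{J}, $H(\cx\vs\cw)=H(\cx)$. The output of $\cw$ then leaves the posterior unchanged, so $B(\cx)B(\cw)=B(\cx)$. Since $h_b>0$, the channel $\cx$ is not perfect and $B(\cx)>0$. Thus $B(\cw)=1$, and $\cw$ is useless. On the other hand $I(\cx)>0$, so the posterior of $\cx$ has $\E|\widehat P(\chi)|^2>0$ for some nontrivial additive character $\chi$. The same quantity for $\cw$ is the $b$-th power of this number, and is positive. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{converse}}\label{converse-app}
We show that a capacity-approaching sequence produces, in the limit, fixed points arbitrarily close to $\Delta_\infty$. We then show that this is possible only for erasure channels.

Here $q=2$. A symmetric channel is a mixture of binary symmetric channels, described by the law of a crossover probability $p\in[0,1/2]$. These laws form a weakly compact set, on which $\vs$, $\cs$ and all the functionals below are continuous. With $\theta=1-2p$ and $\beta=\sqrt{1-\theta^2}$,
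\begin{align*}
\Err=\E p,\qquad B=\E\beta,\qquad H=1-\sum_{i\geq1}g_im_i,\quad\text{where } m_i=\E\theta^{2i},\ \ g_i=\frac1{2i(2i-1)\ln2}.
\end{align*}
Under $\cs$, independent values of $\theta$ are multiplied. We extend the operations and functionals linearly to signed combinations of channels.

Call $\sigma=\cv'-\cv$ an \emph{improvement} if $\cv'\succeq\cv$. Then $\cw\vs\sigma$ is an improvement for every channel $\cw$. By Jensen's inequality $m_i(\sigma)\geq0$, and each of $m_1(\sigma)=0$ and $B(\sigma)=0$ forces $\sigma=0$. For two improvements, \eqref{J} gives, as in \cite{KYMP},
\begin{align}
H(\sigma\vs\sigma')=-H(\sigma\cs\sigma')=\sum_ig_im_i(\sigma)m_i(\sigma')\geq g_1m_1(\sigma)m_1(\sigma')\geq0.\label{pos}
\end{align}

We use two published results.
\begin{itemize}
\item The stability condition \cite{RSU}, \cite[Chapter 4]{RU08}: if a pair with degrees at least $2$ decodes $\cc$, then $\lambda_2\rho'(1)B(\cc)\leq1$.
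\item The Kolmogorov--Rogozin inequality \cite{Rog}: if $S_j$ is a sum of $j$ i.i.d.\ non-constant real random variables, then $\sup_u\pp\{|S_j-u|\leq A\}\to0$ as $j\to\infty$, for each fixed $A$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{converse}]
We may take $\kappa\geq1$. Suppose that a sequence of pairs satisfies the hypotheses and that the design rates $r$ have $\liminf r\geq I(\cc)$. We omit the index of the sequence. Note that $0<I(\cc)<1$. Constants $C,C'$ depend only on $\cc$ and $\kappa$.

\medskip\noindent\emph{Step 1: a bound on the gap.}
Put $\cy_{-1}=\Delta_0$, and let $\cy(s)$, $s\geq-1$, interpolate the $\cy_t$ linearly. Define
\begin{align*}
\cx(s)=\cc\vs\sum_\ell\lambda_\ell\,\cy(s)^{\vs(\ell-1)},\qquad\cy^+(s)=\sum_k\rho_k\,\cx(s)^{\cs(k-1)}.
\end{align*}
For $t\leq s\leq t+1$ we have $\cy^+(s)\succeq\cy_{t+1}\succeq\cy(s)$. Along this path consider the potential of \cite{Mon,KYMP},
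\begin{align*}
\Phi(s)=\sum_\ell L_\ell H(\cc\vs\cy^{\vs\ell})+\lb\,J(\cx,\cy)-\lb\sum_k\frac{\rho_k}kH(\cx^{\cs k}).
\end{align*}
Since $\lb\sum_k\rho_k/k=1-r$, we have $\Phi(-1)\geq r-I(\cc)$. Since the pair decodes $\cc$, $\Phi(s)\to0$ as $s\to\infty$. By the first expression for $J$, the terms of $\Phi'$ which contain $\dot\cy$ cancel. By the second, the remaining terms equal $-\lb H(\dot\cx\cs(\cy^+-\cy))$. Now $\cy^+-\cy$ is an improvement, and $\dot\cx$ is a nonnegative combination of improvements. Hence \eqref{pos} gives
\begin{align}
I(\cc)-r\geq\int_{-1}^\infty\lb\,H\big(\dot\cx\vs(\cy^+-\cy)\big)\,\de s,\label{area}
\end{align}
with a nonnegative integrand. In particular $r\leq I(\cc)$, so $r\to I(\cc)$. With $\kappa_1=\kappa/H(\cc)$, the hypothesis on $\rho$ yields
\begin{align}
\rho'(1)\leq\kappa_1\lb,\qquad\text{and so}\qquad\rho'(1)\lambda_\ell\leq\kappa_1\ell L_\ell.\label{kappa}
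\end{align}

Let $\sigma_t=\cy_{t+1}-\cy_t$ and $s=t+u$ with $0<u<1$. Then
\begin{align*}
\lb\,\dot\cx=\sum_\ell\ell(\ell-1)L_\ell\,\cc\vs\cy(s)^{\vs(\ell-2)}\vs\sigma_t,\qquad\cy^+-\cy=(\cy^+-\cy_{t+1})+(1-u)\sigma_t.
\end{align*}
The mixture $\cy(s)^{\vs(\ell-2)}$ contains $\cy_t^{\vs(\ell-2)}$ with weight $(1-u)^{\ell-2}$. Dropping nonnegative terms in \eqref{area} and integrating over $u$, we get, for all $\ell\geq2$ and $t\geq-1$,
\begin{align}
I(\cc)-r\geq L_\ell\,H\big(\cc\vs\cy_t^{\vs(\ell-2)}\vs\sigma_t\vs\sigma_t\big).\label{onestep}
\end{align}

\medskip\noindent\emph{Step 2: some variable degree keeps positive mass.}
Suppose that $L_\ell\to0$ for each fixed $\ell$, so that $\lb\to\infty$. The function $v(s)=\lb(1-m_1(\cx(s)))$ decreases continuously from $\lb(1-m_1(\cc))$ to $0$. Far along the sequence, it therefore crosses the whole interval $[1/(8\kappa_1),1/(4\kappa_1)]$. During the crossing,
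\begin{align*}
m_1(\cy^+)=\rho(m_1(\cx))\geq1-\kappa_1v\geq3/4.
\end{align*}
If $m_1(\cy)\geq1/2$, then $B(\cy)\leq2^{-1/2}$ and $v\leq\lb B(\cx)\leq\sum_\ell\ell L_\ell2^{-(\ell-1)/2}\to0$. So eventually $m_1(\cy)<1/2$ throughout the crossing. By \eqref{pos}, the integrand of \eqref{area} is then at least $-g_1v'(s)/4$. It follows that $I(\cc)-r\geq g_1/(32\kappa_1)$, a contradiction.

Passing to a subsequence, we may thus assume that $L_{\ell_0}$ is bounded away from zero for some fixed $\ell_0$. By the stability condition, we may also assume that $\mu\equiv\lambda_2\rho'(1)$ converges to a limit $\mu_*$ with $\mu_*B(\cc)\leq1$.

\medskip\noindent\emph{Step 3: limiting fixed points.}
Fix $h\in(0,1/2)$. For each pair, let $t\geq-1$ be the last time at which $B(\cy_t)\geq h$. Along a further subsequence, depending on $h$, we have $\cy_t\to\cz_h$ and $\cy_{t+1}\to\cz_h'$. Here $\sigma=\cz_h'-\cz_h$ is an improvement, since degradation is preserved by weak limits, and $B(\cz_h)\geq h\geq B(\cz_h')$. By \eqref{onestep} and \eqref{pos}, one of the improvements $\sigma$ and $\cc\vs\cz_h^{\vs(\ell_0-2)}\vs\sigma$ vanishes. Since $B$ is multiplicative and $B(\cc)B(\cz_h)>0$, in both cases $B(\sigma)=0$. Therefore
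\begin{align}
\cy_t\to\cz_h,\qquad\cy_{t+1}\to\cz_h,\qquad B(\cz_h)=h.\label{limit}
\end{align}

\medskip\noindent\emph{Step 4: $\Err(\cz_h)=o(h)$ as $h\to0$.}
For any two channels, $\Err(\cv\vs\cw)=\E\min(p_\cv,p_\cw)$, with independent crossover probabilities. Crossover probabilities are subadditive under $\cs$, so $\Err(\cx^{\cs j}\vs\cw)\leq j\,\Err(\cx\vs\cw)$. Consequently, for every $\cw$,
\begin{align*}
\Err(\cy_{t+1}\vs\cw)\leq\rho'(1)\sum_\ell\lambda_\ell\,\Err(\cc\vs\cy_t^{\vs(\ell-1)}\vs\cw).
\end{align*}
Bound the terms with $\ell\geq3$ using $\Err\leq B$ and \eqref{kappa}, and pass to the limit \eqref{limit}:
\begin{align*}
\Err(\cz_h\vs\cw)\leq\mu_*\Err(\cz_h\vs\cc\vs\cw)+Ch^2B(\cw).
\end{align*}
Apply this with $\cw=\Delta_0,\cc,\dots,\cc^{\vs(j-1)}$. Since $\mu_*B(\cc)\leq1$,
\begin{align}
\Err(\cz_h)\leq B(\cc)^{-j}\,\Err(\cz_h\vs\cc^{\vs j})+Cjh^2.\label{iterate}
\end{align}

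For a channel $\cv\neq\Delta_\infty$, let $\Lambda$ be its log-likelihood ratio on input $0$. Let $\tilde\cv$ be the law of $\Lambda$ tilted by $e^{-\Lambda/2}/B(\cv)$. This is an even probability measure on $\mathbb R$, the operation $\vs$ corresponds to convolution of the tilted laws, and
\begin{align*}
\Err(\cv)=\tfrac12B(\cv)\int e^{-|u|/2}\,\tilde\cv(\de u).
\end{align*}
Since $\cc$ is not an erasure channel, $\tilde\cc$ is not a point mass. By the Kolmogorov--Rogozin inequality, $\Err(\cz_h\vs\cc^{\vs j})\leq\eps_j\,h\,B(\cc)^j$, where $\eps_j\to0$ does not depend on $h$. Thus \eqref{iterate} gives $\Err(\cz_h)/h\leq\eps_j+Cjh$. The claim follows by letting $h\to0$ and then $j\to\infty$.

\medskip\noindent\emph{Step 5: the gain at the checks.}
If the inputs of a check have parameters $\beta_1,\dots,\beta_j$, the parameter of its output is
\begin{align*}
\Big(1-\prod_i(1-\beta_i^2)\Big)^{1/2}\leq\Big(\sum_i\beta_i^2\Big)^{1/2}\leq\sum_i\beta_i-\tfrac12\beta_{(2)},
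\end{align*}
where $\beta_{(2)}$ is the second largest value, or $0$ if $j=1$. Averaging and using \eqref{kappa}, we have for $B(\cy_t)\leq1/2$
\begin{align}
B(\cy_{t+1})\leq\mu B(\cc)B(\cy_t)+CB(\cy_t)^2-\tfrac12\E\beta_{(2)}.\label{gain}
\end{align}
In the limit \eqref{limit} this implies $h\leq\mu_*B(\cc)h+Ch^2$ for all small $h$. Hence $\mu_*B(\cc)=1$, and we may assume that $\mu\geq1/2$.

Checks of degree $k\leq\lb$ carry a fraction at most $\lb\sum_k\rho_k/k=1-r$ of the edges. Any other check has $j=k-1\geq2$ inputs, and $j\lambda_2\geq\lb\lambda_2/2\geq1/(4\kappa_1)$ by \eqref{kappa}. Let $F(u)$ be the probability that $\beta>u$ under $\cc\vs\cy_t$. Each input of such a check exceeds $u$ with probability at least $\lambda_2F(u)\geq p_0\equiv F(u)/(4\kappa_1j)$. As $jp_0\leq1/4$, at least two inputs do so with probability at least
\begin{align*}
\binom j2p_0^2(1-p_0)^{j-2}\geq\frac{(jp_0)^2}6.
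\end{align*}
It follows that $\E\beta_{(2)}\geq r(96\kappa_1^2)^{-1}\int_0^1F^2$. The last integral is the expected minimum of two independent copies of $\beta$, so it is weakly continuous. Let $F_h$ be the tail function of $\beta$ under $\cc\vs\cz_h$. The limit of \eqref{gain} now reads
\begin{align*}
\int_0^1F_h^2\leq C'h^2.
\end{align*}
For $\eps\in(0,1)$, use Cauchy--Schwarz on $[0,\eps]$, and the bounds $\int_\eps^1F_h\leq\E\beta^2/\eps$ and $\beta^2\leq4p$ on $[\eps,1]$. This gives
\begin{align*}
B(\cc)\,h=\int_0^1F_h\leq\sqrt{C'\eps}\;h+\frac{4\,\Err(\cz_h)}\eps.
\end{align*}
Divide by $h$, let $h\to0$ using Step 4, and then let $\eps\to0$. We obtain $B(\cc)=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{fountain}}\label{fountain-app}

\begin{proof}
Choose an integer $A$ with $q^2e^{-A\delta/(12q)}\leq\eps$. Let $M=AN$, with $N$ so large that
\begin{align*}
\zeta\equiv\frac1{\ln N}\sum_{k=1}^M\frac1k\leq1+\frac\delta3.
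\end{align*}
The average degree of an output symbol is $M/(\zeta\ln N)$, and the average of the weights $\omega_i=N^{i/n}$ tends to $(N-1)/\ln N$. The neighborhood of an information symbol therefore converges to the following tree. A symbol of weight $\omega$ has a Poisson number of further edges, with mean $\nu\omega$, where
\begin{align*}
\nu=\frac{\alpha M}{\zeta(N-1)}\geq\frac{\alpha A}2.
\end{align*}
By size-biasing, an output symbol reached along an edge has degree uniform in $\{1,\dots,M\}$, and an information symbol reached along an edge has weight uniform in $[1,N]$.

Put $\Pi_u(\cy)=\sum_{j\geq0}e^{-u}\frac{u^j}{j!}\cy^{\vs j}$. Density evolution on this tree is
\begin{align*}
\cx_0=\Delta_0,\qquad\cy_t=\cc\cs\frac1M\sum_{j=0}^{M-1}\cx_t^{\cs j},\qquad\cx_{t+1}=\frac1{N-1}\int_1^N\Pi_{\nu\omega}(\cy_t)\,\de\omega,
\end{align*}
and both sequences increase for $\succeq$. Since $\frac{\de}{\de u}H(\Pi_u(\cy))=-J(\Pi_u(\cy),\cy)$, the two sides telescope again:
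\begin{align*}
J(\cx_{t+1},\cy_t)&=\frac{H(\Pi_\nu(\cy_t))-H(\Pi_{\nu N}(\cy_t))}{\nu(N-1)}\leq\frac\zeta{\alpha M},\\
J(\cx_t,\cy_t)&=\frac{H(\cc\cs\cx_t^{\cs M})-H(\cc)}M\geq\frac{I(\cc)-I(\cy_t)}M.
\end{align*}
With $d_t=H(\cx_t)-H(\cx_{t+1})$, inequality \eqref{Jstep} gives
\begin{align*}
\alpha I(\cy_t)\geq\alpha I(\cc)-\zeta-\alpha Md_t\geq\tfrac23\delta-\alpha Md_t.
\end{align*}
Let $T=\lceil3M\alpha/\delta\rceil$. Some $t<T$ has $d_t\leq1/T$, so $\alpha I(\cy_T)\geq\delta/3$. After $T+1$ rounds, a symbol of weight $\omega\geq1$ is seen through the channel $\Pi_{\nu\omega}(\cy_T)$. By Lemma \ref{ineq}, its error probability is at most
\begin{align*}
q^2B(\Pi_{\nu\omega}(\cy_T))=q^2e^{-\nu\omega(1-B(\cy_T))}\leq q^2e^{-\nu I(\cy_T)/(2q)}\leq q^2e^{-A\delta/(12q)}\leq\eps.
\end{align*}
This proves the theorem.
\end{proof}

\section{Proofs of Corollaries \ref{block}, \ref{dmc} and \ref{entropy}}\label{cor-app}

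\begin{proof}[Proof of Corollary \ref{block}]
Take the pair of Theorem \ref{main} with $b=4$, and let $D$ be its largest degree. For a set $S$ of $s$ variables, let $e(S)\in[5s,Ds]$ be the number of edges leaving it. Suppose that $D^2s\leq n$, and expose these edges one at a time. Each lands on a check already reached with probability at most $D^2s/n$. Hence $S$ has at most $\frac34e(S)$ neighbors with probability at most $2^{Ds}(D^2s/n)^{5s/4}$. There are at most $(en/s)^s$ such sets. So for a small constant $\eta$, with probability $1-o(1)$, every nonempty $S$ with $|S|\leq\eta n$ has more than $\frac34e(S)$ neighbors.

On this event, more than $\frac12e(S)$ checks are joined to $S$ by exactly one edge. Any error pattern with support $S$ violates these checks, so the minimum distance exceeds $\eta n$. Moreover, some variable of $S$ sends more than half of its edges to such checks, and correcting it reduces the number of violated checks. The flipping algorithm thus cannot stop with between $1$ and $\eta n$ errors. Put $\eta'=\eta/(D+1)$. If the algorithm starts with at most $\eta'n$ errors, it makes at most $D\eta'n$ changes and never has more than $\eta n$ errors. It therefore ends at the transmitted codeword. Each change takes a bounded amount of work.

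By Theorem \ref{main} and Lemma \ref{ineq}, there is $T$ such that the limiting error probability after $T$ rounds is at most $\eta'/4$ for all channels under consideration. Neighborhoods of this depth have finitely many shapes, and their empirical frequencies converge in probability to those of the tree. So, on an event of probability $1-o(1)$ which concerns only the graph, the expected number of BP errors is at most $\eta'n/2$ for all these channels and all codewords. Each channel output, and each tie-breaking choice, affects a bounded number of decisions. By the Azuma--Hoeffding inequality, BP leaves more than $\eta'n$ errors with probability at most $e^{-\xi n}$, for some $\xi\in(0,\eta)$ independent of the channel.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dmc}]
Let $U$ be uniform on $\F_q$. Choose $q$ and $f$ so that the law of $f(U)$ is close enough to a capacity-achieving input for its mutual information across $W$ to exceed $R$ bits. Let $\cc$ be the channel which, on input $z$, draws $g\neq0$ and $g'$ uniformly, sends $f(gz+g')$ through $W$, and outputs the result together with $(g,g')$. This channel is symmetric, and $I(\cc)\log_2q>R$. Apply Corollary \ref{block} with $r=R/\log_2q$ and $\delta$ small. The error probability, averaged over the codeword and the $(g_i,g_i')$, is at most $e^{-\xi n}$. The same bound therefore holds for some fixed choice of the coefficients.
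\end{proof}

\begin{proof}[Proof of Corollary \ref{entropy}]
The case $I(\cc)=0$ is immediate. Otherwise, let $\phi(m)$ be the expectation of $H_G(X|Y)$ when $m$ symbols are received. Then $\phi(0)=n$ and $\phi(m)\geq(n-mI(\cc))_+$. The received symbols, together with their indices, are i.i.d.\ given $X$, so $\phi$ is nonincreasing and convex.

Apply Theorem \ref{fountain} with $\eps$ small enough in terms of $\delta$. By Fano's inequality, $\phi(m_1)\leq\delta n$ for $m_1=\lceil(1+\delta)n/I(\cc)\rceil$ and large $n$. This proves the bound in expectation when $\alpha I(\cc)\geq1+\delta$. For smaller $\alpha$, convexity gives
\begin{align*}
\frac1n\phi(\lceil\alpha n\rceil)\leq1-\alpha I(\cc)\frac{1-\delta}{1+\delta}+o(1)\leq1-\alpha I(\cc)+2\delta+o(1).
\end{align*}
Concentration follows as in \cite{AM}. Replacing the indices of one symbol changes $H_G(X|Y)$ by at most $1$, so the Azuma--Hoeffding inequality and the Borel--Cantelli lemma apply.
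\end{proof}

\end{document}
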